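# Burgers turbulence mixes exponentially, uniformly in the viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the generalised Burgers equation on a torus of any dimension, driven by a smooth random potential force, either kicked or white in time. Under the standard embedding condition on the force, we prove that all solutions synchronise exponentially fast, with a rate and a prefactor independent of the viscosity $\nu\in[0,1]$. This gives exponential mixing uniformly in $\nu$. It settles the remaining part of a conjecture of Gomes, Iturriaga, Khanin and Padilla, and answers a question of Iturriaga, Khanin and Zhang.

## 1. Introduction

We study
$$
d\phi+H(\nabla\phi)\,dt=\nu\Delta\phi\,dt+dW(t,x),\qquad x\in\mathbb T^d=\mathbb R^d/\mathbb Z^d,\quad 0\le\nu\le1. \tag{1}
$$
The velocity $u=\nabla\phi$ solves the potential Burgers equation. For $d=1$ and $H=f$ this is $u_t+f'(u)u_x-\nu u_{xx}=\eta$.

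Boritchev [1] showed that, after a time independent of $\nu$ and of the initial data, the averaged Sobolev norms of $u$ reach their turbulent order of magnitude. He called this regime quasi-stationary. We ask how fast the flow becomes truly stationary, and whether this slows down as the Reynolds number $1/\nu$ grows.

### Previous results

- For fixed $\nu>0$, convergence is exponential (Sinai [13]), but the resulting bound on the rate vanishes as $\nu\to0$.
- For $\nu=0$ and $d=1$, E, Khanin, Mazel and Sinai [7] proved hyperbolicity of the global minimiser, and Boritchev [4] proved exponential mixing.
- For $\nu=0$, any $d$, quadratic $H$ and random kicks, Iturriaga, Khanin and Zhang [10] proved almost sure exponential convergence. They build on [9, 11] and on non-uniform hyperbolicity.
- Uniformly in $\nu$, the best rate I know of for a random force is algebraic, $t^{-\delta}$ (Boritchev [2, 3]; see also [5]).
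- Khanin, Zhang and Zhang [12] obtained a $\nu$-independent exponent for quadratic $H$ and one non-random kick repeated periodically. They expect the same for random kicks.

A uniform exponential rate for random forces was conjectured in [8, §4]. It is singled out as the open part of that conjecture in [4], and asked for again in [10].

### Assumptions

The Hamiltonian $H$ is smooth, $D^2H\ge\sigma I$ with $\sigma>0$, and its derivatives grow at most polynomially, as in [1]. Let $\Phi:\mathbb T^d\to\mathbb R^m$ be a smooth embedding. The force is of one of two types.

**(K) Kicks.** $W$ is right-continuous, is constant between integers, and jumps at time $n$ by $F_n=\xi_n\cdot\Phi+\widetilde F_n$. The pairs $(\xi_n,\widetilde F_n)\in\mathbb R^m\times C^\infty(\mathbb T^d)$ are i.i.d. The vector $\xi_n$ has a bounded density and is independent of $\widetilde F_n$. All moments of $|\xi_n|+\|\widetilde F_n\|_{C^4}$ are finite, and $0$ lies in the $C^4$-support of the law of $F_n$.

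**(W) White noise.** $W(t)=\beta(t)\cdot\Phi+\widetilde W(t)$, where $\beta$ is a standard Brownian motion in $\mathbb R^m$ and $\widetilde W$ is an independent $C^\infty(\mathbb T^d)$-valued Wiener process. In this case we also make the usual growth assumption $|DH(p)|\le C(1+|p|)^q$ for some $q<2$.

The terms $\widetilde F_n$ and $\widetilde W$ may vanish. For example, it suffices to force the $2d$ modes $\cos2\pi x_i$, $\sin2\pi x_i$. These hypotheses include those of [4]. A mean velocity $b$ is covered by replacing $H(p)$ with $H(b+p)$.

### Results

Let $S^\nu_{s,t}$ be the solution operator of (1) on $C(\mathbb T^d)$. Write $\operatorname{osc}=\max-\min$, and set
$$
\mathcal D^\nu_{s,t}=\sup_{\phi,\phi'\in C(\mathbb T^d)}\operatorname{osc}\big(S^\nu_{s,t}\phi-S^\nu_{s,t}\phi'\big).
$$

**Theorem 1.** *Assume (K) or (W). There are $C,c>0$ such that*
$$
\mathbb E\,\mathcal D^\nu_{0,t}\le Ce^{-ct}\qquad\text{for all }t\ge1\text{ and all }\nu\in[0,1].
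$$

**Corollary 2.** *For each $\nu\in[0,1]$, almost surely, (1) has a solution $\phi^\nu_*$ defined for all real times, unique up to a constant. The law $\mu_\nu$ of $u^\nu_*(0)=\nabla\phi^\nu_*(0)$ is the unique stationary measure of the velocity (at integer times in case (K)). For $2\le p<\infty$ and $t\ge1$, with constants independent of $\nu$:*

1. $\mathbb E\sup_\phi\|\nabla S^\nu_{0,t}\phi-u^\nu_*(t)\|_{L^p}^p\le C_pe^{-ct}$.
2. *For any initial law, the $p$-Wasserstein distance over $L^p$ between the law of $u(t)$ and $\mu_\nu$ is at most $C_pe^{-ct/p}$ (with $t$ an integer in case (K)).*
3. $\mathbb E\|u^\nu_*(0)-u^0_*(0)\|_{L^2}^2\le C\sqrt\nu\,\log(2/\nu)$ *for $\nu>0$.*

The uniformity in $\nu$ is new even for the classical one-dimensional Burgers equation. For $\nu=0$ and $d\ge2$, the theorem gives convergence in mean, hence mixing, and it covers white noise.

Some non-degeneracy of the force is necessary. If $H=|p|^2/2$ and $W$ does not depend on $x_1$, then that variable evolves freely and $\mathcal D^0_{0,t}\ge c/t$.

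### Method

Section 3 treats $\nu=0$ without hyperbolic theory. We bound the probability of a near-tie between minimisers at a given place and a given scale. The bound is proportional to the volume of the place, and this lets us iterate it.

Sections 4 and 5 transfer the result to $\nu>0$. We drive two optimally controlled diffusions by the same Brownian motion, so that their difference nearly solves a convex quadratic variational problem. The orthogonal projections associated with this problem preserve adaptedness. With them we bring the diffusions within distance $\nu^3$, far below the viscous scale $\nu$, in time $O(\log(1/\nu))$. No Cole–Hopf transformation is used.

Several ingredients are borrowed. Intervals of small forcing are used in [7, 9], and the control representation in [8]. Non-degeneracy of minima through random parameters comes from [11]. Localising the viscous problem by the inviscid one is also the starting point of [12]. Lemma 7 is an analogue of Wegner's estimate for random operators, and the quantity we iterate is modelled on the oscillation seminorms of Keller and Saussol for piecewise expanding maps.

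## 2. Preliminaries

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $d$, $H$, $\Phi$ and the law of the force. On the torus, $|x-y|$ is the distance and $B(x,r)$ the closed ball.

A function is *$M$-semiconcave* if $D^2f\le MI$. On $\mathbb T^d$ it is then $\sqrt d\,M$-Lipschitz. Its superdifferential is $D^+f$. A point $y$ is an *$\eta$-minimum* of $f$ if $f(y)\le\min f+\eta$. Put
$$
W_{s,t}=W(t)-W(s),\qquad |W|_I=\sup_{s,t\in I}\|W_{s,t}\|_{C^4},\qquad R_I=2+|W|_I .
$$
Then $\mathbb ER_{[0,n]}^k\le C_kn^k$ for all $k,n\ge1$.

Equation (1) is solved pathwise, as an equation for $\phi-W_{s,\cdot}$. The operators $S^\nu_{s,t}$ preserve order and commute with adding constants. They are therefore non-expansive for the supremum norm and for $\operatorname{osc}$. We recall their standard variational descriptions [6, 8, 9].

**The inviscid formula.** Let $L$ be the Legendre transform of $H$, so that $0<D^2L\le\sigma^{-1}I$. After integration by parts, the action $\int L(\dot\gamma)\,dr+\int_{(s,t]}W(dr,\gamma_r)$ is
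$$
\mathcal A_{s,t}(\gamma)=\int_s^t\mathcal L(r,\gamma_r,\dot\gamma_r)\,dr+W_{s,t}(\gamma_t),\qquad \mathcal L(r,x,v)=L(v)-\nabla W_{s,r}(x)\cdot v .
$$
Let $A_{s,t}(y,x)$ be its minimum over curves from $y$ to $x$. Then
$$
S^0_{s,t}\phi(x)=\min_y\,[\phi(y)+A_{s,t}(y,x)].
$$
A curve realising this minimum is a *$\phi$-minimiser*. The time-reversed operator is $\check S_{s,t}g(y)=\min_x[A_{s,t}(y,x)+g(x)]$.

Minimisers solve Hamilton's equations
$$
\dot\gamma_r=DH(p_r),\qquad p_r=\pi_r+\nabla W_{s,r}(\gamma_r),\qquad \dot\pi_r=-D^2W_{s,r}(\gamma_r)\dot\gamma_r. \tag{2}
$$
Along a $\phi$-minimiser, $p_r\in D^+(S^0_{s,r}\phi)(\gamma_r)$. This includes $r=s$ if $\phi$ is semiconcave. Likewise $-p_r\in D^+(\check S_{r,t}g)(\gamma_r)$ along a curve realising $\check S_{s,t}g$.

Write $\delta_{s,t}=\mathcal D^0_{s,t}$. From the formula for $S^0$,
$$
\delta_{s,t}=\max_{x,x',y,y'}\big[A_{s,t}(y,x)-A_{s,t}(y,x')-A_{s,t}(y',x)+A_{s,t}(y',x')\big].
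$$
By symmetry, $\delta_{s,t}$ also bounds the oscillation of the difference of any two functions of the form $\check S_{s,t}g$ or $A_{s,t}(\cdot,x)$. It does not increase when the interval is enlarged.

**The viscous formula.** Let $Z$ be an auxiliary Brownian motion run backwards from $Z_t=0$, with probability $\mathbf P$ and expectation $\mathbf E$. A process is *adapted* if its value at time $r$ depends only on $Z|_{[r,t]}$. For a bounded adapted control $\alpha$, put $X_r=x-\int_r^t\alpha+\sqrt{2\nu}Z_r$. For smooth $\phi$,
$$
S^\nu_{s,t}\phi(x)=\min_\alpha\mathbf E\Big[\phi(X_s)+\int_s^t\mathcal L^\nu(r,X_r,\alpha_r)\,dr\Big]+W_{s,t}(x),\qquad \mathcal L^\nu=\mathcal L+\nu\Delta W_{s,r}. \tag{3}
$$
The optimal control is $\alpha_r=DH(\nabla S^\nu_{s,r}\phi(X_r))$.

**Lemma 3.** *Let $\phi$ be $M$-semiconcave, where $M\le\infty$, and let $R=R_{[s,t]}$.*

*(a) $S^\nu_{s,t}\phi$ and $\check S_{s,t}\phi$ are semiconcave with constant $R^C+\min\{M,C/(t-s)\}$. The same holds, with $M=\infty$, for $A_{s,t}$ in each variable.*

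*(b) $\|S^\nu_{s,t}\phi-S^0_{s,t}\phi\|_\infty\le(R+M+t-s)^C\sqrt\nu$.*

*Proof.* (a) This is Kruzhkov's maximum principle argument, as in [1–3]. We may assume that $\nu>0$, that $\phi$ is smooth and that $t-s\le1$.

In case (W), let $k(r)$ be the maximum of $\partial_{ee}(S^\nu_{s,r}\phi-W_{s,r})$ over $x$ and unit vectors $e$. The gradient of the solution is at most $C(k+R)$. Differentiating the equation twice and evaluating at a maximum point gives
$$
k'\le-\sigma(k-CR)_+^2+CR(k+R)^q+CR .
$$
Since $q<2$, we get $k'\le-\sigma k^2/2$ whenever $k\ge R^C$. This gives the claim.

In case (K), the semiconcavity constant satisfies $k'\le-\sigma k^2$ between kicks. There is at most one kick, and it adds at most $CR$.

The case $\nu=0$ follows by vanishing viscosity, and the bound for $\check S$ by time reversal. Finally, $A_{s,t}(y,\cdot)$ is the limit of $S^0_{s,t}(j|\cdot-y|)$ as $j\to\infty$, and similarly in the other variable.

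(b) By (a), the optimal controls of both problems are bounded by $(R+M)^C$. Use each as a competitor in the other problem, pathwise for the inviscid one. The path changes by $\sqrt{2\nu}Z$, and the Lagrangian by $\nu\Delta W_{s,r}$. ∎

In particular, a minimiser on an interval $I$ of length at least $1$ has momentum at most $R_I^C$.

Part (a) of the next lemma is an approximate form of Mather's Lipschitz graph property.

**Lemma 4.** *(a) Let $f,g$ be $M$-semiconcave, let $y$ be an $h^2$-minimum of $f+g$, and let $p\in D^+f(y)$. If $p'\in D^+f(y')$ or $-p'\in D^+g(y')$, then*
$$|p-p'|\le C\big(M|y-y'|+\sqrt M\,h\big).$$

*(b) Let $\gamma$ be a $\phi$-minimiser on $[s,t]$ whose endpoint minimises $S^0_{s,t}\phi+g$. Suppose that $g$ and $A_{s,t}(\gamma_s,\cdot)$ are $M$-semiconcave. Then for every $x$, the point $\gamma_s$ is an $M|x-\gamma_t|^2$-minimum of $\phi+A_{s,t}(\cdot,x)$.*

*Proof.* (a) Let $\tilde p\in D^+g(y)$. We have $-h^2\le(p+\tilde p)\cdot v+M|v|^2$ for all $v$, so $|p+\tilde p|\le2\sqrt Mh$. The upper bound on $g$ now gives
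$$f(y+v)\ge f(y)+p\cdot v-C(M|v|^2+h^2).$$
Let $p'\in D^+f(y')$. Compare this lower bound at $y'+v$ with the upper bounds for $f$ based at $y'$ and at $y$. The result is
$$(p-p')\cdot v\le C\big(M|v|^2+M|y-y'|^2+h^2\big).$$
Optimise in $v$. The other case follows by exchanging $f$ and $g$.

(b) Put $f=\phi(\gamma_s)+A_{s,t}(\gamma_s,\cdot)$. Then $f\ge S^0_{s,t}\phi$, with equality at $\gamma_t$. So $f+g$ and $S^0_{s,t}\phi+g$ have the same minimum, attained at $\gamma_t$. Hence
$$f(x)-S^0_{s,t}\phi(x)\le(f+g)(x)-\min(f+g)\le M|x-\gamma_t|^2.\qquad∎$$

Call an interval $I=[a,b]$ *quiet* if $l=b-a\ge1$ and $|W|_I\le\epsilon_*l^{-3}$, where $\epsilon_*$ is a small constant. Every interval of length at least $1$ is quiet with positive probability.

**Lemma 5.** *On a quiet interval, $A_{a,b}$ is $C/l$-semiconcave in each variable. If $Y$ is the difference of lifts to $\mathbb R^d$ of two minimisers, with momenta $p,p'$, then*
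$$
\sup|Y|\le Cl\big(|Y_a|+|p_a-p'_a|\big),\qquad \sup|Y|\le4\big(|Y_a|+|Y_b|\big). \tag{4}
$$

*Proof.* All momenta are bounded. Perturb a minimiser by $\pm v(r-a)/l$, or by $\pm v(b-r)/l$. For small $v$, the second difference of the action is at most $|v|^2/(\sigma l)+Cl|W|_I|v|^2$. This proves semiconcavity.

By (2),
$$|\dot Y|\le C\big(|\pi-\pi'|+|W|_I|Y|\big),\qquad |\dot\pi-\dot\pi'|\le C|W|_I\big(|Y|+|\dot Y|\big).$$
Integration gives the first bound in (4). Each momentum varies by at most $Cl|W|_I$, so we also get
$$|\dot Y_r-\dot Y_a|\le Cl^2|W|_I\big(|Y_a|+|p_a-p'_a|\big).$$
Now $|p_a-p'_a|\le|\dot Y_a|/\sigma$. For small $\epsilon_*$ it follows that
$$|Y_r-Y_a-(r-a)\dot Y_a|\le\tfrac14\big(|Y_a|+|\dot Y_a|\big).$$
Taking $r=b$ gives $l|\dot Y_a|\le\frac53(|Y_a|+|Y_b|)$, and the second bound follows. ∎

## 3. The inviscid equation

**Proposition 6.** $\mathbb E\min(1,\delta_{0,N})\le Ce^{-cN}$ *for all integers $N\ge1$.*

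### 3.1 Near-ties at a given place and scale

A *window* is an interval $(s,n]$ of length $\tau\le1/2$, where $n$ is an integer in case (K). On a window write
$$
W_{s,r}=W^*_r+\rho(r)\,\xi\cdot\Phi .
$$
In case (K), $\xi=\xi_n$ and $\rho=\mathbf 1_{\{r\ge n\}}$. In case (W), $\xi=\beta(n)-\beta(s)$ and $\rho(r)=(r-s)/\tau$. In both cases $\xi$ has a bounded density, and it is independent of $W^*$ and of the increments outside the window. The action depends on $\xi$ only through the term
$$
\xi\cdot\bar\Phi(\gamma),\qquad \bar\Phi(\gamma)=\int_{(s,n]}\Phi(\gamma_r)\,d\rho(r).
$$
Call the window *bounded* if $|\xi|\le R_0$ and $\sup_r\|W_r^*\|_{C^4}\le R_0$. We fix $R_0$, independently of $\tau$, so that this event has positive probability.

Since $\Phi$ is an embedding, there are $\kappa,\bar\varrho>0$ with the following property. For a ball $B=B(y_0,2\varrho)$, let $E_B$ be the range of $D\Phi(y_0)$ if $\varrho\le\bar\varrho$, and let $E_B=\mathbb R^m$ otherwise. Then for $y,y'\in B$,
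$$
\big|\operatorname{proj}_{E_B}(\Phi(y)-\Phi(y'))\big|\ge\kappa|y-y'|, \tag{5}
$$
and, if $\varrho\le\bar\varrho$,
$$
|D\Phi(y)^{\mathsf T}\zeta|\ge\kappa|\zeta|\qquad\text{for }\zeta\in E_B. \tag{6}
$$

Fix $W^*$ with norm at most $R_0$, two $M$-semiconcave functions $\phi,g$, and $h>0$. For $|\xi|\le R_0$, let $\Gamma(\xi)$ be the set of $\phi$-minimisers on $[s,n]$ that start in $B$ and end at an $h^2$-minimum of $S^0_{s,n}\phi+g$.

**Lemma 7.** *There are $\tau$ and $C$, depending only on $M,R_0,H,\Phi$, such that the following holds on every affine subspace $P\subset\mathbb R^m$ parallel to $E_B$.*

*(a) If $\xi,\xi'\in P$, $\gamma\in\Gamma(\xi)$ and $\gamma'\in\Gamma(\xi')$, then*
$$|\xi-\xi'|+|\gamma_n-\gamma'_n|+|p_n-p'_n|\le C(\varrho+h).$$

*(b) Let $h\le\varrho$. The set of $\xi\in P$ with $\Gamma(\xi)\ne\emptyset$ has Lebesgue measure in $P$ at most $C\varrho^d$. The set of $\xi\in P$ for which two curves of $\Gamma(\xi)$ start at distance at least $\varrho/2$ has measure at most $C\varrho^d(h/\varrho)^2$.*

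*Proof.* The constants below do not depend on $\tau$. Put $y=\gamma_s$, $y'=\gamma'_s$, $\zeta=\xi-\xi'$ and $\eta=|y-y'|+h$. By Lemma 3, all momenta and semiconcavity constants are bounded. The point $y$ is an $h^2$-minimum of $\phi+\check S_{s,n}g$, so Lemma 4(a) gives $|p_s-p'_s|\le C\eta$.

By (2) and Gronwall's inequality, $\gamma-\gamma'$ and $\pi-\pi'$ vary by at most $C\tau(\eta+|\zeta|)$ across the window. Also $|\gamma_r-y|\le C\tau$. Therefore
$$
|\gamma_n-\gamma'_n|+|p_n-p'_n-D\Phi(y)^{\mathsf T}\zeta|\le C\eta+C\tau|\zeta|, \tag{7}
$$
$$
|\bar\Phi(\gamma)-\bar\Phi(\gamma')-\Phi(y)+\Phi(y')|\le C\tau(\eta+|\zeta|). \tag{8}
$$
Use Lemma 4(a) to compare both $p_n$ and $p'_n$ with one element of $-D^+g(\gamma'_n)$. This gives $|p_n-p'_n|\le C(|\gamma_n-\gamma'_n|+h)$. With (7) we obtain
$$|D\Phi(y)^{\mathsf T}\zeta|\le C\eta+C\tau|\zeta|.$$
If $\varrho\le\bar\varrho$ and $\tau$ is small, (6) yields $|\zeta|\le C\eta$. If $\varrho>\bar\varrho$, then $|\zeta|\le2R_0\le C\varrho$. This proves (a) and the first claim of (b).

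For the second claim, suppose that $\gamma,\gamma'\in\Gamma(\xi)$ and $|y-y'|\ge\varrho/2$. Then $\eta\le3|y-y'|$. For small $\tau$, (5) and (8) show that
$$|e\cdot(\bar\Phi(\gamma)-\bar\Phi(\gamma'))|\ge c_0\varrho$$
for a constant $c_0>0$ and some vector $e$ of a fixed orthonormal basis of $E_B$. Call such a $\xi$ an *$e$-tie*.

Consider a line in $P$ parallel to $e$. By (a) and (8), all values of $e\cdot\bar\Phi$ on the sets $\Gamma(\xi)$, with $\xi$ on this line, lie in one interval of length $C\varrho$. For $\gamma\in\Gamma(\xi)$ and $\gamma'\in\Gamma(\xi')$, adding the two near-optimality inequalities gives
$$
(\xi-\xi')\cdot\big(\bar\Phi(\gamma)-\bar\Phi(\gamma')\big)\le2h^2 .
$$
Move in direction $e$ from one $e$-tie to another at distance at least $4h^2/(c_0\varrho)$. By the last inequality, $\max_{\Gamma(\xi)}e\cdot\bar\Phi$ drops by at least $c_0\varrho/2$. This can happen at most $C$ times. So the $e$-ties on the line have length at most $Ch^2/\varrho$. By (a), the lines that contain an $e$-tie have cross-section at most $C\varrho^{d-1}$. Fubini's theorem finishes the proof. ∎

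### 3.2 Proof of Proposition 6

**Good blocks.** Let $T$ and $T'$ be large integers, chosen below. Divide time into blocks of length $T'+T+1$. In each block consider the two windows that end $T'$ and $T'+T$ after its start. The block is *good* if both windows are bounded and the three remaining intervals are quiet. Blocks are good independently, with the same positive probability.

Let $k_*$ be the number of good blocks in $[0,N]$, and suppose that $k_*\ge1$. List their windows as $(s_k,n_k]$, $1\le k\le2k_*$, and denote their parameters by $\xi^k$. Condition on which blocks are good and on all the noise except the $\xi^k$. The $\xi^k$ are then independent, with densities bounded independently of $T$ and $T'$. Write $\mathbb E'$ for the conditional expectation.

By Lemmas 3 and 5 there is an $M$, independent of $\tau,T,T'$, such that the following functions are $M$-semiconcave:

- $A_{t,s_k}(y,\cdot)$ for $t\le s_k-1$;
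- $A_{s_k,t}(\cdot,x)$ and $A_{n_k,t}(\cdot,x)$ for $t\ge n_k+1$.

Fix $\tau$ by Lemma 7 for this $M$. Until $T$ and $T'$ are chosen, constants do not depend on them.

**The quantity to iterate.** Fix an $M$-semiconcave datum $\phi$ at time $s_1$, not depending on the $\xi^k$, and let $\phi_t=S^0_{s_1,t}\phi$. Let $\Omega_k$ be the set of points that minimise $\phi_{s_k}+g$ for some $M$-semiconcave $g$. Any $\phi$-minimiser that extends to time $n_k+1$ lies in $\Omega_k$ at time $s_k$. Define
$$
O_k(x,r)=\operatorname{diam}\big\{\gamma_{s_1}:\ \gamma\text{ is a }\phi\text{-minimiser on }[s_1,s_k],\ \gamma_{s_k}\in\Omega_k\cap B(x,r)\big\},
$$
with $\operatorname{diam}\emptyset=0$. This depends only on $\xi^1,\dots,\xi^{k-1}$. Put
$$
a_k=\sup_{x,\ r>0}\frac{\mathbb E'O_k(x,r)}r,\qquad b_k=\mathbb E'O_k(0,\sqrt d).
$$
Then $a_1\le2$, $b_k\le\sqrt d\,a_k$ and $b_{k+1}\le b_k$.

**A covering inequality.** Fix $x$ and $r\le\sqrt d$. Call the minimisers counted in $O_{k+1}(x,r)$ *relevant*, and let $\Sigma\subset\Omega_k$ be the set of their positions at time $s_k$.

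Given $0<\varrho_0\le C$, put $\varrho_j=2^j\varrho_0$. If $\Sigma\ne\emptyset$, let $j\ge0$ be minimal with $\operatorname{diam}\Sigma\le\varrho_j$. Only bounded values of $\varrho_j$ occur. For each of them fix a $\varrho_j$-net $\mathcal N_j$ of the torus with at most $C\varrho_j^{-d}$ points. Then, for some $y\in\mathcal N_j$, the event
$$
G_{j,y}=\big\{\emptyset\neq\Sigma\subset B(y,2\varrho_j),\ \text{and }\operatorname{diam}\Sigma>\varrho_j/2\text{ if }j\ge1\big\}
$$
occurs. On this event, $O_{k+1}(x,r)\le O_k(y,2\varrho_j)$.

Suppose that, given $\xi^1,\dots,\xi^{k-1}$, each $G_{j,y}$ has probability at most $C\varrho_j^d\theta_j$, with $\theta_j$ deterministic. The factor $\varrho_j^d$ cancels the size of the net, and we get
$$
\mathbb E'O_{k+1}(x,r)\le Ca_k\sum_j\theta_j\varrho_j. \tag{9}
$$
We apply this in three ways.

**(i) Any $k$.** By Lemma 4(b), at time $n_k$ each relevant minimiser is at an $Mr^2$-minimum of $\phi_{n_k}+g$, where $g=A_{n_k,s_{k+1}}(\cdot,x)$. This $g$ does not depend on $\xi^k$. Lemma 7(b), with $h=\varrho_0=\sqrt Mr$, allows $\theta_j=4^{-j}$. Hence
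$$
a_{k+1}\le Ca_k. \tag{10}
$$

**(ii) Even $k$.** A quiet interval of length $T'-\tau$ ends at $s_{k+1}$. Let $t$ be its midpoint. By Lemma 5, $A_{n_k,t}(y,\cdot)$ and $A_{t,s_{k+1}}(\cdot,y)$ are $C/T'$-semiconcave for every $y$. By Lemma 4(b), at time $n_k$ each relevant minimiser is at a $C/T'$-minimum of $\phi_{n_k}+A_{n_k,t}(\cdot,0)$. Taking $h=\varrho_0=C/\sqrt{T'}$ and $r=\sqrt d$ gives
$$
b_{k+1}\le Ca_k/\sqrt{T'}. \tag{11}
$$

**(iii) Odd $k$.** Now $[n_k,s_{k+1}]$ is quiet, of length $T-\tau$. Let $t$ be its midpoint. Put $\lambda=T^{1/4}$, and first let $r\le r_T:=c/(\lambda T)$ with $c$ small.

Fix a ball $B=B(y,2\varrho)$ with $\varrho\le\lambda r$, and an affine subspace $P$ parallel to $E_B$. Consider all relevant minimisers that lie in $B$ at time $s_k$, as $\xi^k$ ranges over $P$. By (i) and Lemma 7(a), their positions and momenta at time $n_k$ differ by at most $C\lambda r$.

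By the first bound in (4), suitable lifts of any two of them stay less than $1/2$ apart until time $s_{k+1}$. At that time the lifts are therefore at most $2r$ apart. By the second bound in (4), at time $t$ all these minimisers lie within $C\lambda r$ of a single point $x_*$. This point may depend on $B$ and $P$, but not on $\xi^k\in P$.

Apply Lemma 4(b) at time $t$, with semiconcavity constant $C/T$. At time $n_k$ these minimisers are at $h^2$-minima of $\phi_{n_k}+A_{n_k,t}(\cdot,x_*)$, where
$$h=C\lambda r/\sqrt T=Cr/\lambda .$$

Take $\varrho_0=h$, and let $T$ be so large that $h\le\lambda r$ and $\lambda\ge\sqrt M$. For $\varrho_j\le\lambda r$, Lemma 7(b) on each $P$, followed by Fubini's theorem, allows $\theta_j=4^{-j}$. For $\varrho_j>\lambda r$, the near-minimality from (i) allows $\theta_j=Mr^2/\varrho_j^2$. So (9) gives $\mathbb E'O_{k+1}(x,r)\le Ca_kr/\lambda$.

For $r>r_T$ we use $\mathbb E'O_{k+1}(x,r)\le b_k$. Together,
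$$
a_{k+1}\le CT^{-1/4}a_k+b_k/r_T. \tag{12}
$$

**Conclusion.** For even $k$, (10)–(12) give
$$
a_{k+2}\le C\Big(T^{-1/4}+\frac1{r_T\sqrt{T'}}\Big)a_k\le\frac{a_k}2,
$$
on choosing first $T$ and then $T'$ large. Hence the set $\Sigma(\phi)$ of starting points of $\phi$-minimisers on $[s_1,N]$ satisfies $\mathbb E'\operatorname{diam}\Sigma(\phi)\le b_{2k_*}\le C2^{-k_*}$.

Let $\phi,\phi'$ be two such data and put $w=\phi'-\phi$. The function $\theta\mapsto S^0_{s_1,N}(\phi+\theta w)(x)$ is concave. For almost every $\theta$, its derivative is the value of $w$ at the starting point of a minimiser. Thus
$$
\mathbb E'\operatorname{osc}\big(S^0_{s_1,N}\phi'-S^0_{s_1,N}\phi\big)\le\operatorname{Lip}(w)\int_0^1\mathbb E'\operatorname{diam}\Sigma(\phi+\theta w)\,d\theta\le C2^{-k_*}.
$$
Apply this with $\phi=A_{s_1-1,s_1}(0,\cdot)$ and $\phi'=A_{s_1-1,s_1}(y,\cdot)$, for $y$ in an $\eta$-net. These kernels are $C$-Lipschitz in $y$, so
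$$\mathbb E'\delta_{0,N}\le\mathbb E'\delta_{s_1-1,N}\le C\eta+C\eta^{-d}2^{-k_*}.$$
Take $\eta=2^{-k_*/(d+1)}$. Since $k_*$ is binomial with $\lfloor N/(T'+T+1)\rfloor$ trials,
$$\mathbb E\min(1,\delta_{0,N})\le C\,\mathbb E\,2^{-k_*/(d+1)}\le Ce^{-cN}.\qquad∎$$

## 4. A non-degenerate reference minimiser

Let $z$ minimise $\mathcal A_{0,N}$ with both endpoints free, and let $p^z$ be its momentum. Put
$$
\phi^-_t=S^0_{0,t}0,\qquad\phi^+_t=\check S_{t,N}0,\qquad\psi_t=\phi^-_t+\phi^+_t-\mathcal A_{0,N}(z).
$$
Then $\psi_t(y)\ge0$ is the excess action of a *best curve through $(t,y)$*, meaning a curve that minimises $\mathcal A_{0,N}$ subject to $\gamma_t=y$.

**Proposition 8.** *For every $K\ge N+1$, with probability at least $1-C/K$ we have $R_{[0,N]}\le K^2$ and*
$$
\psi_t(y)\ge K^{-C}|y-z_t|^2\qquad\text{for all }t\in[0,N],\ y\in\mathbb T^d. \tag{13}
$$

*Proof.* The bound on $R_{[0,N]}$ follows from Markov's inequality. When it holds, all $\phi^\pm_r$ are $K^C$-semiconcave. By Lemma 4(a), a best curve $\gamma$ through $(t,y)$ satisfies
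$$
|p_r-p^z_r|+|DH(p_r)-DH(p^z_r)|\le K^C|\gamma_r-z_r|\qquad(r\ne t). \tag{14}
$$

We claim that one window, from a fixed family of at most $K^C$ windows, satisfies
$$
|y-z_t|\le K^C|\bar\Phi(\gamma)-\bar\Phi(z)|. \tag{15}
$$
In case (K), take the window ending at $n=\max(1,\lceil t\rceil)$, for which $\bar\Phi(\gamma)=\Phi(\gamma_n)$. If $t<n$, apply (14) at time $n$, then go back through one kick and along a straight segment. This gives $|y-z_t|\le K^C|\gamma_n-z_n|$, hence (15).

In case (W), divide $[0,N]$ into equal windows, with length $\tau$ comparable to a large negative power of $K$. On the window containing $t$, (14) shows that $\gamma-z$ varies by at most $K^C\tau|y-z_t|$, while $z$ varies by at most $K^C\tau$. Thus $\bar\Phi(\gamma)-\bar\Phi(z)$ differs from $\Phi(y)-\Phi(z_t)$ by at most $K^C\tau|y-z_t|$. This gives (15).

Now fix a window and all the noise except its parameter $\xi$. The function $\Lambda(\xi)=\min\mathcal A_{0,N}$ is concave and $C$-Lipschitz. On any line parallel to a coordinate vector $e$, the measure $-\Lambda''$ therefore has mass at most $C$. By the Hardy–Littlewood maximal inequality, outside a subset of the line of length $C/\lambda$,
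$$
2\Lambda(\xi)-\Lambda(\xi+\theta e)-\Lambda(\xi-\theta e)\le\lambda\theta^2\qquad\text{for all }\theta\in\mathbb R. \tag{16}
$$
The density of $\xi$ is at most $K^C$. Except with probability $C/K$, all the parameters satisfy $|\xi|\le K$. So if $\lambda$ is a large power of $K$, then (16) holds for all windows and all $e$ with probability at least $1-C/K$.

Test $\Lambda(\xi+\theta e)$ with $z$ and $\Lambda(\xi-\theta e)$ with $\gamma$. Then (16) gives
$$\theta\,e\cdot(\bar\Phi(\gamma)-\bar\Phi(z))-\psi_t(y)\le\lambda\theta^2.$$
Optimising in $\theta$ gives $|e\cdot(\bar\Phi(\gamma)-\bar\Phi(z))|^2\le4\lambda\psi_t(y)$. With (15), this proves (13). ∎

## 5. Contraction at small positive viscosity

**Proposition 9.** *There are $\varepsilon,\nu_0>0$ and integers $N=N(\nu)$, comparable to $\log(1/\nu)$, with the following property. For $0<\nu\le\nu_0$, with probability at least $1-C\nu^\varepsilon$,*
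$$
\operatorname{osc}\big(S^\nu_{0,N}\phi-S^\nu_{0,N}\phi'\big)\le\nu\operatorname{osc}(\phi-\phi')\qquad\text{for all }\phi,\phi'.
$$

*Proof.* By Proposition 6, we can choose $\ell=\lceil C\log(1/\nu)\rceil$ so that $\mathbb P(\delta_{0,\ell-1}>\sqrt\nu)\le\nu$. Put $N=100\ell$ and $K=\nu^{-\varepsilon}$. For small $\nu$, with probability at least $1-C\nu^\varepsilon$, the conclusions of Proposition 8 hold and
$$
\delta_{s,t}\le\sqrt\nu\qquad\text{whenever }[s,t]\subset[0,N]\text{ and }t-s\ge\ell. \tag{17}
$$
Fix such a realisation of the force.

We write $a\lesssim b$ for $a\le K^Cb$, **with $C$ independent of $\varepsilon$**. Only finitely many such exponents occur. We choose $\varepsilon$ so small that each factor $K^C$ is at most $\nu^{-1/40}$, and then take $\nu_0$ small.

**Step 1: the second variation and its Jacobi fields.** Let $\mathcal H=H^1([0,N];\mathbb R^d)$, with norm $\|\cdot\|$, and let $\|\cdot\|_I$ be the $H^1$ norm on a subinterval $I$. Let $Q$ be the second variation of $\mathcal A_{0,N}$ at $z$.

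Applying (13) to the curves $z+\theta V$ and letting $\theta\to0$ gives $\sup|V|^2\lesssim Q(V,V)$. Since $D^2L(\dot z)\ge K^{-C}I$, we also have $Q(V,V)\ge K^{-C}\int|\dot V|^2-K^C\sup|V|^2$. Hence
$$
\|V\|^2\lesssim Q(V,V)\lesssim\|V\|^2. \tag{18}
$$

For $0<s<N$, let $\mathcal H_s$ be the subspace of paths that vanish on $[s,N]$, and let $\Pi_s$ be the $Q$-orthogonal projection onto it. The path $V-\Pi_sV$ equals $V$ on $[s,N]$. On $[0,s]$ it solves the Jacobi equation, with the natural boundary condition at $0$ and the value $V_s$ at $s$. This solution is Lipschitz and depends only on $V_s$. Denote it by $J_sV_s$. We claim that
$$
\|J_se\|_{[0,s-\ell]}\lesssim\nu^{1/8}|e|\qquad(\ell<s<N). \tag{19}
$$

Let $|e|=1$, and let $\gamma$ be a best curve through $(s,z_s+\nu^{1/8}e)$. By semiconcavity, its excess action is $\lesssim\nu^{1/4}$. By (13) and (14), the difference $U=\gamma-z$ of suitable lifts satisfies $|U|+|\dot U|\lesssim\nu^{1/8}$ on $[0,N]$.

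Both $\gamma$ and $z$ are critical for variations in $\mathcal H_s$. Taylor's formula therefore gives $|Q(U,V)|\lesssim\nu^{1/4}\|V\|$ for $V\in\mathcal H_s$. By (18), $\|\Pi_sU\|\lesssim\nu^{1/4}$.

For $t\le s-\ell$, the point $\gamma_t$ minimises $\phi^-_t+A_{t,s}(\cdot,\gamma_s)$. By (17), $\operatorname{osc}(A_{t,s}(\cdot,\gamma_s)-\phi^+_t)\le\sqrt\nu$, so $\psi_t(\gamma_t)\le\sqrt\nu$. By (13) and (14) again, $\|U\|_{[0,s-\ell]}\lesssim\nu^{1/4}$. Since $\nu^{1/8}J_se=U-\Pi_sU$ on $[0,s]$, this proves (19).

**Step 2: optimal diffusions stay near $z$.** Let $\phi_t=S^\nu_{0,t}\phi$ with $\phi$ smooth. Let $(X,\alpha)$ be the optimal process in (3) with $X_N=x$. Put $I_0=[\ell+1,N-\ell]$ and fix $t\in I_0$.

Lemma 3(b), applied from time $1$, and (17) give
$$
\operatorname{osc}(\phi_t-\phi^-_t)+\operatorname{osc}\big(A_{t,N}(\cdot,x)-\phi^+_t\big)\lesssim\sqrt\nu. \tag{20}
$$
By (13), there is a smooth $g$ with $|D^2g|\le C$ and $K^{-C}|y-z_t|^2\le g(y)\le\psi_t(y)$. By (20), subtracting $g$ lowers the minimum of $\phi_t+A_{t,N}(\cdot,x)$ by an amount $\lesssim\sqrt\nu$. So, by Lemma 3(b), the function
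$$h_r=\phi_r-S^\nu_{t,r}(\phi_t-g),\qquad t\le r\le N,$$
satisfies $h_t=g$ and $h_N(x)\lesssim\sqrt\nu$.

Put $b=DH(\nabla\phi_r)$. Strong convexity of $H$ gives
$$\partial_rh+b\cdot\nabla h-\nu\Delta h\ge\tfrac\sigma2|\nabla h|^2.$$
Thus $e^{\sigma h/2\nu}$ is a supersolution of the linear equation
$$
\partial_rw+b\cdot\nabla w=\nu\Delta w. \tag{21}
$$
Solutions of (21) satisfy $w_N(x)=\mathbf Ew_t(X_t)$. Therefore
$$\mathbf Ee^{\sigma g(X_t)/2\nu}\le e^{\sigma h_N(x)/2\nu}.$$
It follows that, except with $\mathbf P$-probability $e^{-\sigma/(2\sqrt\nu)}$, we have $g(X_t)\le h_N(x)+\sqrt\nu$, and so $|X_t-z_t|\lesssim\nu^{1/4}$.

By (20), $z_t$ is a $K^C\sqrt\nu$-minimum of $\phi^+_t+\phi_t$. On the same event, Lemma 4(a) then gives $|\nabla\phi_t(X_t)-p^z_t|\lesssim\nu^{1/4}$, hence $|\alpha_t-\dot z_t|\lesssim\nu^{1/4}$.

Lift $z$ to $\mathbb R^d$. On $I_0$, take the lift of $X$ that is nearest to $z$ at time $N-\ell$. This choice is adapted. We always have $|\alpha|\lesssim1$ on $I_0$, and the expected measure of the exceptional times is at most $Ne^{-\sigma/(2\sqrt\nu)}$. Integrate $\alpha-\dot z$, and use Markov's inequality and the Gaussian tail of $\sqrt{2\nu}Z$. For each $t\in I_0$ we obtain, now for the lifts,
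$$
|X_t-z_t|+|\alpha_t-\dot z_t|\lesssim\nu^{1/4}\qquad\text{with }\mathbf P\text{-probability at least }1-\nu^8. \tag{22}
$$

**Step 3: two diffusions with the same noise.** Let $(X',\alpha')$ be the optimal process with $X'_N=x'$, for the same $\phi$ and the same $Z$. On $I_0$, let $Y=X-X'$ be the difference of the lifts. The Brownian terms cancel, so $\dot Y=\alpha-\alpha'$, and $|Y|+|\dot Y|\lesssim1$ surely. For random paths put
$$[\![V]\!]_I=(\mathbf E\|V\|_I^2)^{1/2},\qquad [\![V]\!]=[\![V]\!]_{[0,N]}.$$

Let $V$ be adapted, uniformly Lipschitz, and supported in an interval $I\subset I_0$. Then $\alpha+\theta\dot V$ is an admissible control, with path $X+\theta V$. By optimality,
$$
\mathbf E\int_I\big[\mathcal L^\nu_x(t,X,\alpha)\cdot V+\mathcal L^\nu_v(t,X,\alpha)\cdot\dot V\big]\,dt=0.
$$
Subtract the same identity for $X'$. The result is a bilinear expression in $(Y,\dot Y)$ and $(V,\dot V)$. Its coefficients are the Hessian of $\mathcal L^\nu$, averaged over the segment from $(X',\alpha')$ to $(X,\alpha)$.

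These coefficients are always $\lesssim1$. By (22), at each time they differ from those of $Q$ by $\lesssim\nu^{1/4}$, except with probability $2\nu^8$. The Cauchy–Schwarz inequality gives
$$
|\mathbf E\,Q(Y,V)|\lesssim\big(\nu^{1/4}[\![Y]\!]_I+\nu^4\big)[\![V]\!]. \tag{23}
$$
Here $Q(Y,V)$ involves only the values of $Y$ on $I$.

For $0\le k<40$, obtain $I_{k+1}$ from $I_k$ by removing length $\ell+1$ at each end. Then $I_{40}$ has length $18\ell-81\ge1$. Write $I_k=[t_0,t_3]$, $t_1=t_0+\ell+1$ and $t_2=t_3-1$, so that $I_{k+1}=[t_1,t_2-\ell]$. Let $\chi$ be the piecewise linear cutoff equal to $1$ on $[t_0+1,t_2]$ and to $0$ outside $I_k$. Define
$$
V=(\Pi_{t_2}-\Pi_{t_1})(\chi Y).
$$
Since $\mathcal H_{t_1}\subset\mathcal H_{t_2}$, the operator $\Pi_{t_2}-\Pi_{t_1}$ is a $Q$-orthogonal projection, and $\Pi_{t_1}V=0$. Explicitly,
$$
V=\begin{cases}0&\text{on }[t_2,N],\\ Y-J_{t_2}Y_{t_2}&\text{on }[t_1,t_2],\\ J_{t_1}V_{t_1}&\text{on }[0,t_1].\end{cases}
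$$
The value $V_t$ uses $Y$ only at times $\ge t$. Hence **$V$ is adapted**, and $\chi V$ is admissible in (23).

We have $Q(V,V)=Q(\chi Y,V)$. The integrands of $Q(\chi Y,V)$ and $Q(Y,\chi V)$ differ only on $[t_0,t_0+1]$. On that interval, (19) gives $\|V\|_{[t_0,t_0+1]}\lesssim\nu^{1/8}\|V\|$. With (18) and (23),
$$
[\![V]\!]^2\lesssim\mathbf E\,Q(\chi Y,V)\lesssim\big(\nu^{1/8}[\![Y]\!]_{I_k}+\nu^4\big)[\![V]\!].
$$
On $I_{k+1}$ we have $Y=V+J_{t_2}Y_{t_2}$, and (19) bounds the last term. By the choice of $\varepsilon$,
$$
[\![Y]\!]_{I_{k+1}}\le\nu^{-1/40}\big(\nu^{1/8}[\![Y]\!]_{I_k}+\nu^4\big)\le\nu^{1/10}[\![Y]\!]_{I_k}+\nu^{7/2}.
$$
Forty iterations give $[\![Y]\!]_{I_{40}}\le\nu^3$. In particular, $\mathbf E|X_t-X'_t|\le C\nu^3$ for $t\in I_{40}$.

**Step 4: the linearised equation.** Let $w$ solve (21) on $[0,N]$. Its oscillation does not increase in time. On $[1,N]$ we have $|b|\le b_*$, where $1\le b_*\lesssim1$. Rescale space by $\nu/b_*$ and time by $\nu/b_*^2$. The interior gradient estimate for the heat equation with bounded drift then gives
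$$\|\nabla w_t\|_\infty\lesssim\nu^{-1}\operatorname{osc}w_0\qquad(t\ge2).$$
Taking $t\in I_{40}$, we find
$$
|w_N(x)-w_N(x')|\le\mathbf E|w_t(X_t)-w_t(X'_t)|\lesssim\nu^2\operatorname{osc}w_0.
$$
Thus $\operatorname{osc}w_N\le\nu\operatorname{osc}w_0$.

Equation (21) is the linearisation of (1) along $\phi_t$, and the event we fixed does not depend on $\phi$. Integrating along the segment between two smooth initial data proves the proposition for smooth data. The general case follows by density. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Since $\mathcal D^\nu_{0,t}$ does not increase in $t$, it suffices to consider integer times $n$. By Lemma 3, $\mathcal D^\nu_{0,1}\le R_{[0,1]}^C$. By Lemma 3(b), applied from time $1$,
$$
\mathcal D^\nu_{0,n}\le\min\big(R_{[0,1]}^C,\ \delta_{1,n}\big)+(R_{[0,n]}+n)^C\sqrt\nu\qquad(n\ge2).
$$
The variables $R_{[0,1]}$ and $\delta_{1,n}$ are independent. Proposition 6 therefore gives
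$$
\mathbb E\mathcal D^\nu_{0,n}\le Ce^{-cn}+Cn^C\sqrt\nu. \tag{24}
$$
This settles $\nu=0$.

Let $0<\nu\le\nu_0$ and $N=N(\nu)$. For $n\le N$ we have $\sqrt\nu\le e^{-cN}\le e^{-cn}$, so (24) suffices. Now let $n>N$. The Lipschitz constant of $S^\nu_{0,N}$ for $\operatorname{osc}$ never exceeds $1$. By Proposition 9, its expectation is at most $\nu+C\nu^\varepsilon\le e^{-cN}$, after decreasing $\nu_0$. Disjoint time blocks are independent, so
$$
\mathbb E\mathcal D^\nu_{0,n}\le\mathbb E\mathcal D^\nu_{0,1}\;e^{-cN\lfloor(n-1)/N\rfloor}\le Ce^{-c(n-1)/2}.
$$

Finally, let $\nu_0\le\nu\le1$. With probability at least $1/2$ we have $R_{[0,2]}\le C$. On this event the drift in (21) is bounded on $[1,2]$, uniformly in the initial data. The parabolic Harnack inequality shows that $S^\nu_{0,2}$ then contracts oscillations by a factor $1-c$, with $c$ independent of $\nu\in[\nu_0,1]$. Independence again gives exponential decay. ∎

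**Proof of Corollary 2.** Modulo constants, the sets $S^\nu_{-n,t}C(\mathbb T^d)$ decrease with $n$. By Theorem 1, their diameters tend to zero almost surely. Their limit defines the unique solution $\phi^\nu_*$ on the whole time axis. It is a function of the past force and is covariant under time shifts (integer shifts in case (K)). Hence $\mu_\nu$ is stationary.

Let $w$ be a difference of two $M$-semiconcave functions. Then $|\nabla w|\le CM$, and $\Delta w$ is a measure of mean zero and total variation at most $4dM$. Integration by parts gives
$$
\|\nabla w\|_{L^p}^p\le(CM)^{p-1}\operatorname{osc}w\qquad(p\ge2). \tag{25}
$$
At time $t\ge1$ we can take $M=R_{[t-1,t]}^C$, and then $\mathcal D^\nu_{0,t}\le CM$. By the Cauchy–Schwarz inequality,
$$\mathbb E\big[M^{p-1}\mathcal D^\nu_{0,t}\big]\le C_p\big(\mathbb E\mathcal D^\nu_{0,t}\big)^{1/2}.$$
This proves statement 1. Coupling solutions through the same force gives statement 2 and the uniqueness of $\mu_\nu$.

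For statement 3, apply Lemma 3(b) on successive unit intervals along $\phi^0_*$, and use non-expansiveness. This gives
$$
\operatorname{osc}\big(\phi^\nu_*(0)-\phi^0_*(0)\big)\le\mathcal D^\nu_{-n,0}+\sqrt\nu\sum_{j=-n}^{-1}R_{[j-1,j+1]}^C .
$$
By (25), $\mathbb E\|u^\nu_*(0)-u^0_*(0)\|_{L^2}^2\le Ce^{-cn}+Cn\sqrt\nu$. Take $n=\lceil C\log(2/\nu)\rceil$. ∎
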